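\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cpb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\T}{\mathcal{T}}
\newcommand{\bs}{\mathbin{\natural}}
\newcommand{\rev}{\mathrm{rev}}

\title{Universality of exotic surfaces in the 4-ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that smooth isotopy, restricted to a single topological isotopy class of ribbon surfaces in the 4-ball, realizes every computably enumerable equivalence relation. In particular it is undecidable, and there is an infinite family of pairwise exotic surfaces on which every computable invariant is constant, including the cobordism map on Khovanov homology. We also show that a homotopy 4-ball embeds in $S^4$ if and only if it gives every link the same slice Euler characteristic as the standard ball.
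\end{abstract}

\maketitle

\section{Introduction}

Two smooth surfaces in $B^4$ are \emph{exotically knotted} if they are isotopic rel boundary topologically but not smoothly. Hayden and Sundberg \cite{HS} showed that a finite calculation can certify this difference: the maps that the surfaces induce on Khovanov homology may disagree. The reach of such combinatorial methods has grown quickly. They now detect exotic compact 4-manifolds \cite{RW} and exotic Mazur manifolds \cite{Na}, and a recent preprint announces that they detect exotic 4-spheres \cite{OA,Ve}. Khovanov homology has blind spots, such as rim surgery \cite{RZ}, but there knot Floer homology can succeed \cite{JMZ}.

One might therefore hope that some collection of computable invariants classifies the smooth surfaces in a given topological isotopy class. The classical undecidability theorems for 4-manifolds and for higher-dimensional knots \cite{Ma,NW}, and refinements such as \cite{KLR}, do not rule this out, because the objects they compare already have different fundamental groups. The corresponding algorithmic question for homeomorphic 4-manifolds is posed in \cite{Ba}.

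We show that the smooth classification is as hard as it could be. An equivalence relation on $\nn$ is \emph{computably enumerable} if some algorithm lists its related pairs. A sequence of surfaces is \emph{computable} if some algorithm takes $n$ to a movie of the $n$th surface.

\begin{thm}\label{thm:main}
For every sufficiently large $g$, there are a knot $K\subset S^3$ and a topological isotopy class $\T$, rel boundary, of connected, oriented, genus-$g$ surfaces in $B^4$ bounded by $K$ with the following property. For every computably enumerable equivalence relation $\sim$ on $\nn$, there is a computable sequence of smooth ribbon surfaces $S_0,S_1,\ldots\in\T$ such that
\[
S_m \text{ and } S_n \text{ are smoothly isotopic rel boundary}\quad\Longleftrightarrow\quad m\sim n.
\]
\end{thm}

For example, the isomorphism problem for finitely presented groups and the PL homeomorphism problem for closed triangulated manifolds both embed in the smooth isotopy problem for this one topological surface.

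By a \emph{computable invariant} we mean an algorithm that halts on each movie of a ribbon surface in $\T$, and whose output depends only on the smooth isotopy class rel boundary. The Khovanov map is an example, taken up to sign and written using a fixed diagram of $K$. So is the Khovanov map of any fixed cable of the surface.

\begin{cor}\label{cor:blind}
The class $\T$ contains infinitely many pairwise exotically knotted ribbon surfaces on which every computable invariant takes the same value. If $S$ is one of them, no algorithm decides whether a given ribbon surface in $\T$ is smoothly isotopic to $S$ rel boundary.
\end{cor}

Here the family is chosen first, and it defeats all computable invariants at once.

\begin{rem}
The genus in Theorem~\ref{thm:main} depends on the size of a group presentation, and we do not estimate it. The argument does not reach disks or surfaces whose complement has cyclic fundamental group, and we only treat isotopy rel boundary.
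\end{rem}

Our surfaces all come from one cobordism $C\subset S^3\times[0,1]$. Drilling out an arc that joins the two ends, and attaching a band parallel to it, gives a surface in $B^4$. Its smooth type depends only on the homotopy class of the arc in the complement of $C$, and this is how a word problem enters. Topologically, one end of $C$ is merely a puncture, and pushing it around loops on $C$ shows that our arcs all give the same topological surface. Smoothly, the two ends are tied together. We detect this with exceptional spheres in an infinite branched cover.

The use of Stein structures to exclude exceptional spheres follows Akbulut and Matveyev \cite{AM}. The idea of applying a Stein obstruction in an infinite cover assembled by boundary sums, after embedding the irrelevant summands in $B^4$, is due to Davis, Hayden, Huang, Ruberman and Sunukjian \cite{DHHRS}. The encoding of equivalence relations by word problems goes back to Miller \cite{Mi}.

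\smallskip
\textbf{Connections with exotic 4-balls.} Freedman, Gompf, Morrison and Walker \cite{FGMW} proposed detecting an exotic 4-ball through the surfaces that knots and links bound in it. Our second result says that a version of this strategy detects every ball that does not embed in $S^4$. Let $\Delta$ be a compact, contractible, smooth 4-manifold with boundary $S^3$. For an oriented link $L\subset S^3$, let $\chi_\Delta(L)$ be the largest Euler characteristic of a smooth oriented surface in $\Delta$ with boundary $L$ and no closed components. A surface in $B^4$ fits in a collar, so $\chi_\Delta\geq\chi_{B^4}$.

\begin{thm}\label{thm:balls}
The manifold $\Delta$ embeds smoothly in $S^4$ if and only if $\chi_\Delta(L)=\chi_{B^4}(L)$ for every oriented link $L$.
\end{thm}

According to the account in \cite{Ve}, the preprint \cite{OA} constructs balls $\Delta$ that do not embed in $S^4$. If that is correct, then the slice Euler characteristic of some link depends on the smooth structure of the 4-ball. None of our proofs uses \cite{OA}.

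\section{Preliminaries}

Throughout, 4-manifolds are oriented and embeddings between them preserve orientation. Surfaces are oriented and properly embedded unless stated otherwise, and isotopies of surfaces are ambient and rel boundary.

\subsection{Ribbon surfaces}
We describe a ribbon surface by a \emph{movie}: a finite sequence of polygonal links with rational vertices, starting from the empty link, in which each step is an elementary isotopy, a birth, or a band move. The following is \cite[Lemma~4.7]{MWW} in the smooth case and the Alexander trick in the topological case.

\begin{lem}\label{lem:diffeo}
If a diffeomorphism (resp.\ homeomorphism) of $B^4$ fixes $\partial B^4$ pointwise and carries $\Sigma$ to $\Sigma'$, then $\Sigma$ and $\Sigma'$ are smoothly (resp.\ topologically) isotopic.
\end{lem}

Write $\pi(R)=\pi_1(B^4\setminus R)$. If $R$ is ribbon, then $\pi_1(S^3\setminus\partial R)\to\pi(R)$ is onto. Consider a finite presentation with generators $x_1,\dots,x_d$ and relations of the form $x_i=ux_ju^{-1}$. Take $d$ trivial disks and, for each relation, attach an oriented band from the $i$th disk to the $j$th along an arc that reads the word $u$. The result is a ribbon surface whose group has the given presentation, with the $x_i$ as meridians \cite[\S6.2]{GS}. Adding full twists to the bands does not change the presentation.

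\subsection{Double branched covers}\label{subsec:covers}
Write $M(R)$ for the double cover of the ambient manifold branched along $R$. Let $\bar\pi(R)$ be the quotient of $\pi(R)$ by the squares of the meridians. Then $\pi_1M(R)$ is the subgroup of $\bar\pi(R)$ consisting of words of even length in the meridians. We use the following standard facts; see \cite{AK} and \cite[\S6.3]{GS}.

\begin{enumerate}
\item[(M1)] If $R$ is built from $d$ disks and some bands, then $M(R)$ is obtained from $\natural^{d-1}(S^1\times B^3)$ by attaching a 2-handle along the preimage of the core of each band. For the relation $x_i=ux_ju^{-1}$, this circle represents $ux_ju^{-1}x_i$. A full twist in a band changes the framing of its handle by $2$ or $-2$, according to handedness.
\item[(M2)] If a plumbing of unknotted annuli and M\"obius bands is pushed into $B^4$, its double cover is the corresponding plumbing of disk bundles over spheres. Tying a knot $P$ into a band, without twisting, ties $P\#P^r$ into the corresponding attaching circle and preserves its framing. Here $P^r$ is the reverse of $P$.
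\item[(M3)] Boundary sums of surfaces lift to boundary sums. Adding a tube along an arc changes the cover by surgery on the circle lying over the arc.
\end{enumerate}

\subsection{From cobordisms to surfaces}\label{subsec:arcs}
Let $\Omega=S^3\times[0,1]$, and let $C\subset\Omega$ be a connected cobordism between knots $K_0$ and $K_1$ that contains a segment $\{p\}\times[0,1]$. Let $\alpha_1=\{q\}\times[0,1]$ be a nearby parallel segment disjoint from $C$. By an \emph{arc} we mean an embedded arc in $\Omega\setminus C$ that agrees with $\alpha_1$ near its endpoints.

An arc has two normal framings rel endpoints. We use the one that, together with the tangent vector, is homotopic rel endpoints to the restriction of a fixed product trivialization of $T\Omega$. Isotopies preserve this choice. A diffeomorphism of $\Omega$ that is the identity near $\partial\Omega$ either preserves it for all arcs or changes it for all arcs. This defines a homomorphism to $\zz/2$, so \emph{a product of commutators preserves the framings}.

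Each arc $\alpha$ is isotopic to $\alpha_1$ in $\Omega$. Hence there is a diffeomorphism from $\Omega\setminus\nu(\alpha)$ to $\Omega\setminus\nu(\alpha_1)=B^4$ that is the identity on the two ends and is given by the framings on the neck $S^2\times[0,1]$. It carries $C$ to a surface $V(C,\alpha)\subset B^4$, whose boundary is a split link independent of $\alpha$. Fix an oriented band that joins the two components of this link near $p$ and runs straight across the neck. Attaching it in a collar gives a surface
\[
\Sigma(C,\alpha)\subset B^4,
\]
whose boundary is a knot independent of $\alpha$. It is well defined up to smooth isotopy by Lemma~\ref{lem:diffeo}.

The boundary knot meets the neck in two parallel strands. Filling in the neck with $(B^3,B^1)\times[0,1]$ restores $\Omega$ and closes the band up into a tube. We obtain the surface $C^\alpha$ given by adding a tube to $C$ along $\alpha$. The core of the strip $B^1\times[0,1]$ is a path $\beta_\alpha\subset C^\alpha$ that runs from $K_0$ over the tube to $K_1$.

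\begin{lem}\label{lem:arcs}
Let $\alpha$ and $\alpha'$ be arcs.
\begin{enumerate}
\item[(a)] If they are homotopic rel endpoints in $\Omega\setminus C$, then $\Sigma(C,\alpha)$ and $\Sigma(C,\alpha')$ are smoothly isotopic.
\item[(b)] If a homeomorphism of $(\Omega,C)$ is the identity near $\partial\Omega$ and matches the framed neighborhoods of $\alpha$ and $\alpha'$, then the two surfaces are topologically isotopic.
\item[(c)] If the two surfaces are smoothly isotopic, then some diffeomorphism $(\Omega,C^\alpha)\to(\Omega,C^{\alpha'})$ is the identity on $\partial\Omega$ and carries $\beta_\alpha$ to $\beta_{\alpha'}$.
\end{enumerate}
\end{lem}

\begin{proof}
Homotopic arcs in a 4-manifold are isotopic, so (a) and (b) follow from Lemma~\ref{lem:diffeo}. For (c), extend the final map of the isotopy by the identity over $(B^3,B^1)\times[0,1]$.
\end{proof}

\subsection{Exceptional spheres}
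An \emph{exceptional sphere} is a smoothly embedded sphere of square $-1$. Recall that a handlebody with handles of index at most two is a Stein domain if its attaching link has a Legendrian representative for which each framing is at most $tb-1$ \cite{El,Go}. Boundary sums of Stein domains are Stein. The following is a standard consequence of Seiberg--Witten theory (cf.\ \cite{FM}).

\begin{lem}\label{lem:spheres}
Let $W_1,\dots,W_m$ be connected Stein domains, and let $y$ be the class of an exceptional sphere in $W_1\#\cdots\#W_m\#n\cpb$. Then $y\cdot\sigma=0$ for every $\sigma\in H_2(W_1)$.
\end{lem}

\begin{proof}
Join the boundary components by arcs through the connected sum necks, missing the sphere and a representative of $\sigma$. Removing them replaces the sum of the $W_i$ by their boundary sum. By Lisca and Mati\'c \cite[\S3]{LM}, this Stein domain embeds in a minimal surface $N$ of general type with $b_2^+>1$. Its canonical class $\kappa$ has $\kappa^2>0$. The basic classes of $N\#n\cpb$ are $\pm\kappa\pm e_1\pm\dots\pm e_n$, where the $e_i$ are the exceptional classes of the blowups \cite{Wi,FS}.

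Reflection in $y$ is induced by a diffeomorphism, so it permutes the basic classes. It therefore commutes with the operator on rational homology
\[
\Theta(v)=2^{-n-1}\sum_{c\text{ basic}}(c\cdot v)\,c=(\kappa\cdot v)\,\kappa+\sum_i(e_i\cdot v)\,e_i.
\]
Thus $y$ is an eigenvector of $\Theta$. Basic classes are characteristic, so they pair oddly with $y$, and $\Theta(y)\neq0$. The eigenspaces with nonzero eigenvalue are the line of $\kappa$ and the span of the $e_i$. Since $y^2<0$, the class $y$ lies in the latter, which is orthogonal to $\sigma$.
\end{proof}

\section{Distinguishing the surfaces}

\subsection{A core example}
Let $A\subset S^3$ be an unknotted M\"obius band with three half-twists, and let $T=\partial A$, a trefoil. Choose the handedness so that the double cover of $B^4$ branched along the pushed-in band is the disk bundle $E$ over $S^2$ with Euler number $-3$. Let $\sigma$ denote its zero section.

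Along two disjoint squares of $A$, plumb on unknotted M\"obius bands, each with one half-twist of the same handedness. This attaches two bands $b_1,b_2$ to $T$. Given a knot $P$, tie $P$ into each $b_i$ without twisting. Let $C_P\subset\Omega$ be the trace of these two band moves, performed at time $1/2$. It is a cobordism from $T$ to a link $J_P$. Write $U$ for the unknot.

From now on, $P$ is the positive untwisted Whitehead double of the right-handed trefoil. It is topologically slice \cite[\S11.7]{FQ}, it has a Legendrian representative with $tb=1$ \cite{AM}, and it is unknotted by changing one positive crossing in its clasp. Put $Z=M(C_P)$. The lower boundary of $Z$ is a lens space, to which we can glue $E$.

\begin{prop}\label{prop:core}
The cobordisms $C_U$ and $C_P$ are orientable of genus one, $J_P$ is a knot, and $J_U$ is the unknot. Moreover:
\begin{enumerate}
\item[(a)] $Z$ is simply connected, and $E\cup Z$ is a Stein domain.
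\item[(b)] One can attach four 2-handles to the upper boundary of $Z$ to obtain a manifold $Z^+$ such that $E\cup Z^+\cong B^4\#7\cpb$ contains an exceptional sphere having intersection number $\pm1$ with $\sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
Orient $T$. The two edges of a plumbing square point the same way along $A$, so the square, viewed as a band attached to $T$, is incompatible with the orientation. Its union with $b_i$ is a M\"obius band, so $b_i$ is compatible. Hence both cobordisms are orientable.

By (M2), the manifold $E\cup M(C_U)$ is obtained from $B^4$ by attaching 2-handles along a $(-3)$-framed unknot and two $(-1)$-framed meridians. Blowing down three times identifies it with $B^4\#3\cpb$. The two-bridge link $J_U$ thus has double cover $S^3$, so it is the unknot. It follows that $J_P$ is a knot and that both cobordisms have genus one.

The diagram for $E\cup Z$ is the same, with $P\#P^r$ tied into each meridian. These curves still generate the fundamental group of the lens space, so $Z$ is simply connected. They have Legendrian representatives with $tb=3$, linking an unknot with $tb=-1$. This proves (a).

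For (b), attach a $(-1)$-framed handle along a crossing circle, with linking number zero, at each of the four clasps. Blowing these down unknots both meridians and preserves all framings and linking numbers. Either meridian then gives the required sphere.
\end{proof}

\subsection{A family of surfaces}\label{subsec:family}
We will take the boundary sum of $C_P$ with two ribbon surfaces. One carries a word problem. The other is needed because a trivial tube would add an $S^2\times S^2$ summand to the double cover, and then Lemma~\ref{lem:spheres} would not apply. We avoid this by sending the tube around a complicated loop. The next lemma is proved in Appendix~\ref{app}.

\begin{lem}\label{lem:disk}
There are a ribbon disk $D$ with a meridian $x$, and a word $z\in\pi(D)$ of even length, with the following property. If $Q$ is obtained from $M(D)$ by surgery, with either framing, on a circle representing $zxz^{-1}x$, then every compact submanifold of the universal cover of $Q$ embeds in $\rr^4$.
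\end{lem}

Now let $R\subset B^4$ be any connected ribbon surface bounded by a knot such that $M(R)$ is Stein. Form the boundary sum of pairs
\[
(\Omega,C)=(\Omega,C_P)\bs(B^4,R\bs D)
\]
at the lower end. Choose the point $p\in T$ of \S\ref{subsec:arcs} next to the summing region and away from the bands $b_i$. Use the same letter $x$ for the meridians of $C_P$, $R$ and $D$ that the sum identifies. For $\delta\in\pi(R\bs D)$, let $\alpha_\delta$ be an arc that first traverses $\delta$ and then follows $\alpha_1$.

Let $\Pi\subset\pi(R)$ be the \emph{peripheral subgroup}, that is, the image of the fundamental group of the normal circle bundle of $R$. It contains $x$ as a central element. For $\gamma$ in the commutator subgroup $\Pi'=[\Pi,\Pi]$, define
\[
\Sigma_\gamma=\Sigma(C,\alpha_{z\gamma}).
\]
These surfaces have genus $g(R)+2$ and a common boundary knot $K$. By Lemma~\ref{lem:arcs}(a), the smooth isotopy class of $\Sigma_\gamma$ depends only on the group element $\gamma$.

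\subsection{The obstruction}

\begin{thm}\label{thm:diff}
If $\Sigma_\gamma$ and $\Sigma_{\gamma'}$ are smoothly isotopic, then $\gamma$ and $\gamma'$ have the same image in $\bar\pi(R)$.
\end{thm}

\begin{proof}
We first describe the cover $X_\gamma=M(C^{\alpha_{z\gamma}})$. By (M3), it is obtained from $Z\bs M(R)\bs M(D)$ by surgery on a circle representing
\[
(z\gamma)\,x\,(z\gamma)^{-1}x=zxz^{-1}x,
\]
where we have used that $\gamma$ commutes with $x$. Isotoping this circle into $M(D)$ gives an identification
\[
X_\gamma=Z\bs M(R)\bs Q
\]
rel boundary. The framing used in $Q$ may depend on $\gamma$, but the fundamental group $\Lambda=\pi_1M(R)*\pi_1Q$ does not. Let $\lambda,\lambda'\in\Lambda$ be the images of $z\gamma$ and $z\gamma'$. Since $\pi_1M(R)$ injects into $\Lambda$, it suffices to prove that $\lambda=\lambda'$.

The universal cover $\widetilde X_\gamma$ consists of copies $Z^\mu$ of $Z$, indexed by $\mu\in\Lambda$, together with copies of the universal covers of $M(R)$ and $Q$. These pieces are glued along 3-balls in their boundaries, in the pattern of a tree. Let $Y^\mu$ be the upper boundary of $Z^\mu$, which is a component of $\partial\widetilde X_\gamma$. Let $L^\mu$ be the punctured lens space obtained by removing the gluing ball from the lower boundary of $Z^\mu$.

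Let $Y_0$ be the lower boundary of $X_\gamma$. The manifolds $M(R)$ and $M(D)$ have no handles of index greater than two, so $\pi_1Y_0\to\Lambda$ is onto. This map is independent of $\gamma$. The preimage $\widetilde Y_0$ is therefore a connected manifold, independent of $\gamma$, that contains all the $L^\mu$.

The path $\beta_{\alpha_{z\gamma}}$ lifts to the branch locus of $X_\gamma$, where it crosses the surgery region $D^2\times S^2$ once. Pushing it to the boundary of this region makes it parallel to a lift of $\alpha_{z\gamma}$. So it is homotopic to the loop $\lambda$ followed by a path across $Z$. Its lift to $\widetilde X_\gamma$ starting at the basepoint of $\widetilde Y_0$ therefore ends on $Y^\lambda$.

Suppose now that $\Sigma_\gamma$ and $\Sigma_{\gamma'}$ are smoothly isotopic. The diffeomorphism of Lemma~\ref{lem:arcs}(c) lifts to a diffeomorphism $X_\gamma\to X_{\gamma'}$ that is the identity on $Y_0$. This lifts in turn to
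\[
f\colon\widetilde X_\gamma\longrightarrow\widetilde X_{\gamma'},\qquad f|_{\widetilde Y_0}=\mathrm{id},\qquad f(Y^\lambda)=Y^{\lambda'}.
\]
The last equality holds because $f$ matches the lifted paths. The map $Y^\lambda\to Y^{\lambda'}$ covers the identity of $(S^3,J_P)$. It is thus either the identity or the covering involution, and both extend over $Z$.

Assume that $\lambda\neq\lambda'$. Glue $E$ to both covers along $L^\lambda\subset\partial E$. Attach the four handles of Proposition~\ref{prop:core}(b) along $Y^\lambda$ in the domain, and along their images in $Y^{\lambda'}$ in the target. Then $f$ extends to a diffeomorphism of the enlarged manifolds that is the identity on $E$.

In the domain, $E$ and the handles are attached to the same piece $Z^\lambda$. Their union is $E\cup Z^+$ cut open along a 3-ball, which the spheres can be arranged to miss. So there is an exceptional sphere having intersection number $\pm1$ with $\sigma$. Applying $f$, we find such a sphere in the target.

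In the target, however, $E$ and the handles are attached to different pieces. The sphere and $\sigma$ lie in a finite boundary sum of compact connected manifolds of the following kinds:
\begin{itemize}
\item the union of $E$ and $Z^\lambda$, which embeds in the Stein domain $E\cup Z$;
\item the union of $Z^{\lambda'}$ and the four handles, a copy of $Z^+$, which embeds in $B^4\#7\cpb$;
\item other copies of $Z$, each of which embeds in a copy of $E\cup Z$;
\item submanifolds of the universal cover of $Q$, which embed in $B^4$ by Lemma~\ref{lem:disk};
\item submanifolds of the universal cover of $M(R)$.
\end{itemize}
Those of the last kind embed in Stein domains, because a covering space of a Stein manifold is Stein \cite{St} and so is exhausted by Stein domains. We may take all these embeddings into the interiors of their targets. The boundary sum then embeds in the connected sum of the targets, with $\sigma$ lying in the summand $E\cup Z$. This contradicts Lemma~\ref{lem:spheres}.
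\end{proof}

\section{Exotically knotted surfaces}

To prove Theorem~\ref{thm:main}, it remains to show that the surfaces $\Sigma_\gamma$ are topologically isotopic, to write down their movies, and to choose $R$.

\subsection{Topological isotopy}

\begin{prop}\label{prop:top}
The surfaces $\Sigma_\gamma$, for $\gamma\in\Pi'$, are all topologically isotopic.
\end{prop}

\begin{proof}
We first move the knotting in the bands $b_i$ toward the upper end of $\Omega$. Since $P$ is topologically slice, there is a locally flat concordance, rel endpoints, from the trivial arc in a 3-ball to the arc knotted by $P$. It has a product neighborhood extending the untwisted framings at both ends \cite[\S9.3]{FQ}. Thickening the arc to a band gives disjoint flat 3-balls
\[
b_i\times[1/2,1]\hookrightarrow S^3\times[1/2,1],\qquad i=1,2.
\]
Each is a product on the unknotted band until time $2/3$, a product on the knotted band from time $5/6$ on, and a product near the feet of the band throughout.

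Form a locally flat cobordism $C'$ in the same way as $C$, but attach the unknotted bands at time $1/2$ and let their edges follow the sides of these balls. Push the bands up through the balls to time $5/6$, where they are knotted, and then straight down to time $1/2$. This is a topological isotopy from $C'$ to $C$. We obtain a homeomorphism $h$ of $\Omega$ with $h(C)=C'$ that is the identity near $\partial\Omega$ and near the arcs $\alpha_\delta$.

Let $\Omega^-$ be the part of $\Omega$ below time $2/3$. There $C'$ is the smooth cobordism $C_U\bs R\bs D$, whose upper end is an unknot. Cap this end with a standard ball pair $(B^4,B^2)$. Given $\ell\in\Pi$, choose a loop on $R$, together with a normal vector field along it, that represents $\ell$. Shrink the cap, slide it down $\{p\}\times[0,2/3]$, carry it around this loop following the normal field, and return it to its original position. Extend this motion to an isotopy of the capped pair that is stationary near the lower boundary.

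The final map restricts to a diffeomorphism $\Phi_\ell$ of $(\Omega^-,C'\cap\Omega^-)$, which we take to be the identity near the boundary. During the isotopy, the lower endpoint of an arc stays fixed, while its upper endpoint runs down $\alpha_1$, around $\ell$, and back up. Hence $\Phi_\ell(\alpha_\delta)$ is homotopic to $\alpha_{\delta\ell}$ in the complement of the surface, for every $\delta$.

Since $\gamma\in\Pi'$, some product $\Phi$ of commutators of the maps $\Phi_\ell$ carries $\alpha_z$ to an arc homotopic to $\alpha_{z\gamma}$. It preserves the framings of \S\ref{subsec:arcs}. After an isotopy in the complement of the surface, it therefore matches the framed neighborhoods of $\alpha_z$ and $\alpha_{z\gamma}$. Extend $\Phi$ by the identity to $\Omega$, and apply Lemma~\ref{lem:arcs}(b) to $h^{-1}\Phi h$.
\end{proof}

\subsection{Movies}

\begin{lem}\label{lem:movie}
Each $\Sigma_\gamma$ is ribbon. A movie for it can be computed from a word for $\gamma$ in a fixed finite generating set of $\pi(R)$.
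\end{lem}

\begin{proof}
The surface $V(C,\alpha_1)$ is ribbon. Indeed, it is obtained from the standard ribbon annulus $T\times[0,1]\subset B^3\times[0,1]$ by attaching two bands and summing with $R\bs D$.

Represent $z$ and the generators of $\pi(R)$ by loops in the lower boundary $S^3\setminus K_0$, based at $q$. If $\delta$ is a concatenation of these loops and their inverses, then $\alpha_\delta$ is homotopic to the arc that follows the graph of $\delta$ in a collar of the lower boundary and then continues along $\alpha_1$. Identify $S^3$ with $SU(2)$. The map $(y,t)\mapsto(q\,\delta(t)^{-1}y,\,t)$ of the collar straightens this arc, and it preserves framings because $SU(2)$ is simply connected. It replaces the product collar of $K_0$ by the trace of a loop of knots in $S^3\setminus\{q\}$.

Thus $\Sigma_\gamma$ has a movie in three parts: a fixed movie of $V(C,\alpha_1)$, then one fixed isotopy for each letter of $z\gamma$, and finally a fixed band move.
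\end{proof}

\subsection{Encoding an equivalence relation}

\begin{prop}\label{prop:group}
Let $\approx$ be a computably enumerable equivalence relation on $\nn$. In every sufficiently large genus, there are a surface $R$ as in \S\ref{subsec:family} and a computable sequence of words $\gamma_n\in\Pi'$ such that
\begin{enumerate}
\item[(a)] if $m\approx n$, then $\gamma_m=\gamma_n$ in $\pi(R)$, and
\item[(b)] if $m\not\approx n$, then $\gamma_m\neq\gamma_n$ in $\bar\pi(R)$.
\end{enumerate}
\end{prop}

\begin{proof}
The recursively presented group
\[
H=\langle\, t,h_0,h_1,\ldots\mid h_m=h_n\text{ whenever }m\approx n\,\rangle
\]
is free on $t$ and the equivalence classes. The Higman--Neumann--Neumann construction embeds it, by explicit words, in a recursively presented group on two generators. Higman's theorem embeds that group in a finitely presented one \cite[IV.3 and IV.7]{LS}. So $H$ embeds in a group $G=\langle g_1,\dots,g_k\mid s_1,\dots,s_l\rangle$, and we may regard $t$ and $h_n$ as words in the $g_i$ that are computable from $n$.

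Put $w_n=[h_n,t]$. If $m\not\approx n$, then $w_m\neq w_n$ in $H$, and hence in $G$. If $m\approx n$, then $h_m$ and $h_n$ differ by a product of conjugates of the relators and their inverses. In that case $w_m=w_n$ in any group in which the words $s_r$ are central.

Every countable group embeds in a finitely generated simple group \cite{Sc}. Choose such an embedding $G\times\zz/2\subset\Gamma$, and let $\iota$ generate the factor $\zz/2$. Then $\Gamma$ is generated by finitely many conjugates $\iota_1=\iota,\iota_2,\dots,\iota_d$ of $\iota$. Choose words $u_j$ and $\ell_i$ in letters $x_1,\dots,x_d$ such that the substitution $x_j\mapsto\iota_j$ sends $u_jx_1u_j^{-1}$ to $\iota_j$ and $\ell_i$ to $g_i$. Write $s_r(\ell)$ for the result of replacing each $g_i$ by $\ell_i$ in $s_r$. Let $R$ be a ribbon surface associated to the relations
\[
x_j=u_jx_1u_j^{-1},\qquad x_1=\ell_ix_1\ell_i^{-1},\qquad x_j=s_r(\ell)\,x_j\,s_r(\ell)^{-1},
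\]
for all $i,j,r$, with $x=x_1$. The first relations make $R$ connected.

We adjust $R$ without changing its group. If $\partial R$ is disconnected, then some disk meets two boundary components. Joining these by a band parallel to that disk adds only a trivial relation. So we may assume that $\partial R$ is a knot. Boundary sums with an unknotted punctured torus then give any larger genus. Finally, by (M1), we can add full twists to the bands until every framing in $M(R)$ is negative enough for $M(R)$ to be Stein.

The band for the relation $x_1=\ell_ix_1\ell_i^{-1}$ has both feet on the first disk. Its core closes up to a loop on $R$, with a pushoff that represents $\ell_i$ up to powers of $x_1$. Hence $\ell_i\in\Pi$, and $\gamma_n=w_n(\ell)$ lies in $\Pi'$. The third relations make the words $s_r(\ell)$ central, which gives (a). All the relations hold in $\Gamma$, and $\iota^2=1$. So there is a homomorphism $\bar\pi(R)\to\Gamma$ taking $\gamma_n$ to $w_n\in G$, which gives (b).
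\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\sim_e$ be the equivalence relation generated by the pairs that the $e$th program lists. Identify $\nn\times\nn$ computably with $\nn$, and declare $(e,m)\approx(e',n)$ when $e=e'$ and $m\sim_e n$. This relation is computably enumerable. Apply Proposition~\ref{prop:group} to it, with $R$ of genus $g-2$. By Proposition~\ref{prop:top}, the resulting surfaces $\Sigma_\gamma$ lie in a single topological isotopy class $\T$.

Any computably enumerable equivalence relation $\sim$ equals $\sim_e$ for some $e$. Put $S_n=\Sigma_{\gamma_{(e,n)}}$. This is a computable sequence of ribbon surfaces by Lemma~\ref{lem:movie}. If $m\sim n$, then $S_m$ and $S_n$ are smoothly isotopic by Proposition~\ref{prop:group}(a) and Lemma~\ref{lem:arcs}(a). Otherwise they are not, by Proposition~\ref{prop:group}(b) and Theorem~\ref{thm:diff}.
\end{proof}

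\begin{proof}[Proof of Corollary~\ref{cor:blind}]
Let $A_k$ be the set of $n$ such that the $n$th program halts on input $n$ with output $k$. These sets are disjoint and nonempty. Declare $m\sim n$ if $m=n$ or if both lie in the same $A_k$, and take the surfaces $S_n$ given by Theorem~\ref{thm:main}. Choose $n_k\in A_k$. The surfaces $S_{n_0},S_{n_1},\dots$ are pairwise exotically knotted.

Suppose that a computable invariant $I$ satisfies $I(S_{n_j})\neq I(S_{n_k})$. Consider the program that, on input $n$, outputs $k$ if $I(S_n)=I(S_{n_j})$ and outputs $j$ otherwise. It always halts. Let $e$ be its index. If its output on $e$ is $k$, then $e\in A_k$, so $I(S_e)=I(S_{n_k})$ and the output should have been $j$. If its output is $j$, then $e\in A_j$, so $I(S_e)=I(S_{n_j})$ and the output should have been $k$. This contradiction proves the first claim.

An algorithm recognizing the smooth isotopy class of $S_{n_j}$ would be a computable invariant separating it from the others. This proves the second claim.
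\end{proof}

\section{Surfaces in homotopy 4-balls}

This section is independent of the preceding ones. Let $\Delta$ be as in Theorem~\ref{thm:balls}, and put $X=\Delta\cup B^4$. By the disk theorem, the complement of the interior of any smooth 4-ball in $X$ is diffeomorphic to $\Delta$. Say that two surfaces bounded by the same link have the same \emph{type} if they are diffeomorphic rel boundary as abstract oriented surfaces.

\begin{lem}\label{lem:planar}
There is a planar surface $F\subset\Delta$, possibly disconnected and without closed components, with the following property. If $\partial F$ bounds a surface of the same type in $B^4$, then $\Delta$ embeds in $S^4$.
\end{lem}

\begin{proof}
Take a handle decomposition of $X$, and let $X_2$ be the union of the handles of index at most two. In a simply connected 4-manifold, a regular neighborhood of a graph lies in the interior of a smooth ball. Applying this to the union of the 3- and 4-handles shows that $X_2$ contains a copy of $\Delta$. Applying it to the 0- and 1-handles gives a ball $B$ containing them in its interior.

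Make $\partial B$ transverse to the cores of the 2-handles. Let $F$ be the part of these cores lying in $X\setminus\mathring B\cong\Delta$, with any orientation. Thinning the 2-handles moves $X_2$ into a regular neighborhood of $B\cup F$. This neighborhood is determined by the link $\partial F$, the type of $F$, and the normal Euler number of each component of $F$ relative to the zero framings of its boundary circles. In a homology ball, these Euler numbers are determined by the linking numbers of $\partial F$. A surface of the same type in $B^4$ therefore gives an embedding of the neighborhood in $B\cup B^4=S^4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:balls}]
Suppose that $\Delta$ embeds in $S^4$. A surface in $\Delta$, together with the complementary ball of $X$, misses some small ball in $X$. The union therefore embeds in $S^4$, where the complement of the ball is $B^4$. Hence $\chi_\Delta=\chi_{B^4}$.

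Conversely, suppose that $\chi_\Delta=\chi_{B^4}$, and take $F$ from Lemma~\ref{lem:planar}. Let $L_1,\dots,L_n$ be the components of $L=\partial F$. The $r$ components of $F$ partition their indices into $r$ blocks. We will mark the blocks by local knots, so that the Euler characteristic determines the type.

Choose a leader in each block. Give the remaining indices, across all blocks, weights $c_i$ that are distinct powers of two. Give each leader the weight that makes the sum over its block zero. A nonempty signed sum of distinct powers of two is never zero, so
\[
\sum_{i\in I}c_i=0\quad\Longleftrightarrow\quad I\text{ is a union of blocks.}
\]
Fix a large integer $N$. Let $k_i$ be the sum of $Nc_i$ right-handed trefoils, where a negative number means left-handed trefoils. Let $L'$ be obtained by tying $k_i$ locally into each $L_i$.

An arc in a surface joining two boundary components has a neighborhood $(B^3,B^1)\times[0,1]$. Replacing $B^1$ by a knotted arc preserves the abstract surface, and ties a knot into one boundary component and its concordance inverse into the other. Doing this along arcs from each leader to the other members of its block, we see that $L'$ bounds a copy of $F$ in $\Delta$. By hypothesis, it then bounds a surface $F'\subset B^4$ without closed components such that $\chi(F')\geq\chi(F)$. If $F'$ has $r'$ components and total genus $g'$, this says
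\begin{equation}\label{eq:chi}
r'-g'\geq r.
\end{equation}
In particular $g'\leq n$.

Let $I$ index the boundary of one component of $F'$. The signature of a link is at most, in absolute value, the first Betti number of a connected surface that it bounds in $B^4$ \cite{Mu}. Applied to this component, this gives
\[
\Bigl|\operatorname{sign}(L_I)-2N\sum_{i\in I}c_i\Bigr|\leq 3n,
\]
where $L_I$ is the corresponding sublink of $L$. There are finitely many such sublinks. So, if $N$ was chosen large enough, $I$ must be a union of blocks. Thus $r'\leq r$, and \eqref{eq:chi} forces $r'=r$ and $g'=0$.

So $F'$ is planar and induces the same partition as $F$. Knotting along arcs of $F'$ now ties the concordance inverse $-k_i$ into each boundary component. The knots $k_i\#-k_i$ are slice, so the resulting link is concordant to $L$. Hence $L$ bounds a surface of the same type as $F$ in $B^4$, and Lemma~\ref{lem:planar} applies.
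\end{proof}

\appendix
\section{The auxiliary ribbon disk}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:disk}]
Take three trivial disks with meridians $x,y_1,y_2$, and put $a=xy_1$ and $b=xy_2$. For $k=0,1,2$, set
\[
v_k=a^{m_1}b\,a^{m_2}b\cdots b\,a^{m_7},\qquad m_i=100+10k+i.
\]
Let $z=v_0$, and let $D$ be a ribbon disk associated to the two relations
\[
x=(v_1a)\,y_1\,(v_1a)^{-1},\qquad x=(v_2b)\,y_2\,(v_2b)^{-1}.
\]
In $\langle x,y_1,y_2\mid x^2,y_1^2,y_2^2\rangle$, the words of even length form the free group on $a,b$, and conjugation by $x$ inverts both generators. Hence $xv^{-1}x=v^{\rev}$ for any word $v$ in $a,b$, where $v^{\rev}$ is $v$ read backwards. By (M1), the surgery circle and the two attaching circles of $M(D)$ represent, respectively,
\[
r_0=v_0v_0^{\rev},\qquad r_1=v_1\,a\,v_1^{\rev},\qquad r_2=v_2\,b\,v_2^{\rev}.
\]

Each $r_k$ is a positive cyclic word made of powers of $a$ separated by single letters $b$. The cyclic sequences of exponents are
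\begin{align*}
r_0&:\ (2m_1,m_2,\dots,m_6,\,2m_7,\,m_6,\dots,m_2),\\
r_1&:\ (2m_1,m_2,\dots,m_6,\,2m_7+1,\,m_6,\dots,m_2),\\
r_2&:\ (2m_1,m_2,\dots,m_6,\,m_7,m_7,\,m_6,\dots,m_2),
\end{align*}
each with its own values of the $m_i$. No ordered pair of consecutive exponents occurs twice among them. So no relator is a proper power, and a piece, in the sense of small cancellation theory, contains at most two letters $b$. Each relator contains at least twelve. The presentation $\langle a,b\mid r_0,r_1,r_2\rangle$ therefore satisfies $C(6)$, and its 2-complex is diagrammatically reducible \cite{Ge}. By Corson and Trace \cite{CT}, every finite subcomplex of the universal cover of such a complex collapses to a graph.

Let $W$ be the 5-manifold obtained from $M(D)\times[0,1]$ by attaching a 2-handle along the framed surgery circle in $M(D)\times\{1\}$. It is a handlebody modeled on this 2-complex, and $Q\subset\partial W$ induces an isomorphism $\pi_1Q\to\pi_1W$. Thus $\widetilde Q\subset\partial\widetilde W$.

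Let $Q_0\subset\widetilde Q$ be a compact submanifold, which we may enlarge to be connected. Choose a larger compact submanifold $Q_1$ such that $\pi_1Q_0\to\pi_1Q_1$ is trivial. Then $Q_1$ lies in the boundary of a finite connected subhandlebody $W_1\subset\widetilde W$, whose 2-complex collapses to a graph. Homotopic links of circles in a 4-manifold are isotopic, so each elementary collapse of a 2-cell is realized by cancelling a 2-handle against a 1-handle. Hence $\partial W_1$ is a connected sum of copies of $S^1\times S^3$. Its universal cover is an open subset of $S^4$, and the inclusion of $Q_0$ lifts to this cover. Since $Q_0$ has nonempty boundary, the lift misses a point of $S^4$, so $Q_0$ embeds in $\rr^4$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AK} S. Akbulut and R. Kirby, \emph{Branched covers of surfaces in 4-manifolds}, Math. Ann. 252 (1980).
\bibitem{AM} S. Akbulut and R. Matveyev, \emph{Exotic structures and adjunction inequality}, Turkish J. Math. 21 (1997).
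\bibitem{Ba} S. Bastl et al., \emph{Algorithms in 4-manifold topology}, arXiv:2411.08775.
\bibitem{CT} J. Corson and B. Trace, \emph{Diagrammatically reducible complexes and Haken manifolds}, J. Austral. Math. Soc. Ser. A 69 (2000).
\bibitem{DHHRS} M. Davis, K. Hayden, J. Huang, D. Ruberman and N. Sunukjian, \emph{Exotic aspherical 4-manifolds}, arXiv:2411.19400.
\bibitem{El} Y. Eliashberg, \emph{Topological characterization of Stein manifolds of dimension $>2$}, Internat. J. Math. 1 (1990).
\bibitem{FS} R. Fintushel and R. Stern, \emph{Immersed spheres in 4-manifolds and the immersed Thom conjecture}, Turkish J. Math. 19 (1995).
\bibitem{FGMW} M. Freedman, R. Gompf, S. Morrison and K. Walker, \emph{Man and machine thinking about the smooth 4-dimensional Poincar\'e conjecture}, Quantum Topol. 1 (2010).
\bibitem{FQ} M. Freedman and F. Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.
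\bibitem{FM} R. Friedman and J. Morgan, \emph{Algebraic surfaces and Seiberg--Witten invariants}, J. Algebraic Geom. 6 (1997).
\bibitem{Ge} S. Gersten, \emph{Reducible diagrams and equations over groups}, in Essays in group theory, Springer, 1987.
\bibitem{Go} R. Gompf, \emph{Handlebody construction of Stein surfaces}, Ann. of Math. 148 (1998).
\bibitem{GS} R. Gompf and A. Stipsicz, \emph{4-manifolds and Kirby calculus}, Amer. Math. Soc., 1999.
\bibitem{HS} K. Hayden and I. Sundberg, \emph{Khovanov homology and exotic surfaces in the 4-ball}, J. Reine Angew. Math. 809 (2024).
\bibitem{JMZ} A. Juh\'asz, M. Miller and I. Zemke, \emph{Transverse invariants and exotic surfaces in the 4-ball}, Geom. Topol. 25 (2021).
\bibitem{KLR} M. Kegel, S. Y. Li and Q. Ren, \emph{Small undecidable groups and unrecognizable 4-manifolds}, arXiv:2609.10461.
\bibitem{LM} P. Lisca and G. Mati\'c, \emph{Tight contact structures and Seiberg--Witten invariants}, Invent. Math. 129 (1997).
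\bibitem{LS} R. Lyndon and P. Schupp, \emph{Combinatorial group theory}, Springer, 1977.
\bibitem{Ma} A. Markov, \emph{The insolubility of the problem of homeomorphy}, Dokl. Akad. Nauk SSSR 121 (1958).
\bibitem{Mi} C. F. Miller III, \emph{On group-theoretic decision problems and their classification}, Ann. of Math. Studies 68, 1971.
\bibitem{MWW} S. Morrison, K. Walker and P. Wedrich, \emph{Invariants of 4-manifolds from Khovanov--Rozansky link homology}, Geom. Topol. 26 (2022).
\bibitem{Mu} K. Murasugi, \emph{On a certain numerical invariant of link types}, Trans. Amer. Math. Soc. 117 (1965).
\bibitem{NW} A. Nabutovsky and S. Weinberger, \emph{Algorithmic unsolvability of the triviality problem for multidimensional knots}, Comment. Math. Helv. 71 (1996).
\bibitem{Na} G. Nahm, \emph{Khovanov homology can distinguish exotic Mazur manifolds}, arXiv:2510.10809.
\bibitem{OA} OpenAI, \emph{Exotic four-spheres detected by Khovanov homology}, preprint, December 2026, as reported in \cite{Ve}.
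\bibitem{RW} Q. Ren and M. Willis, \emph{Khovanov homology and exotic 4-manifolds}, arXiv:2402.10452.
\bibitem{RZ} Q. Ren and F.-R. Zhan, \emph{Insensitivity of Khovanov homology under rim surgery}, arXiv:2607.25302.
\bibitem{Sc} P. Schupp, \emph{Embeddings into simple groups}, J. London Math. Soc. (2) 13 (1976).
\bibitem{St} K. Stein, \emph{\"Uberlagerungen holomorph-vollst\"andiger komplexer R\"aume}, Arch. Math. 7 (1956).
\bibitem{Ve} A. Verjovsky, \emph{Conditional consequences of the proposed exotic four-spheres for four-manifolds and solenoids}, arXiv:2612.09805.
\bibitem{Wi} E. Witten, \emph{Monopoles and four-manifolds}, Math. Res. Lett. 1 (1994).
\end{thebibliography}

\end{document}
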